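\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{them}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\XX}{{\mathfrak X}}
\newcommand{\ch}{{\mathrm{ch}}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\half}[1]{\lfloor #1/2\rfloor}

\title{Chern character for $\ell^1$-crossed products by discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
For an arbitrary countable group $G$ acting on a separable $C^*$-algebra $A$ of type I, we prove that the non-commutative Chern character identifies $\Ktop_*(G;A)\otimes\cc$ with the local cyclic homology of the Banach algebra $\ell^1(G,A)$. In particular, the local cyclic homology of $\ell^1(G)$ is the direct sum, over the conjugacy classes of elements of finite order, of the homology groups of their centralizers. Puschnigg obtained this formula for hyperbolic and non-positively curved groups. The theorem also carries the Chern character isomorphism for twisted $K$-theory, proved for orbifolds by Tu and Xu, over to gerbes on quotient stacks $[M/G]$ for actions that need not be proper.
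\end{abstract}

{\small\tableofcontents}

\section{Introduction}

The Chern character is the principal tool for computing $K$-groups, twisted or not, up to torsion. For a compact manifold it identifies complexified $K$-theory with de Rham cohomology. Baum and Connes \cite{BC} extended this to proper actions of discrete groups. Tu and Xu \cite{TX} treated any orbifold $\XX$ with an $S^1$-gerbe $\alpha$, and obtained isomorphisms
\begin{equation}\label{eq:TX}
K^*_\alpha(\XX)\otimes\cc\;\cong\; HP_*(C_c^\infty(\Gamma,L))\;\cong\; H^*_c(\XX,\alpha).
\end{equation}
Here $C_c^\infty(\Gamma,L)$ is the twisted convolution algebra, and the last group is a twisted de Rham cohomology of the inertia orbifold. They also asked which theory should receive a Chern character isomorphism for a general differentiable stack.

Beyond proper stacks, the basic examples are the quotients $[M/G]$ by arbitrary actions of discrete groups. For these, the topological counterpart of $K^*_\alpha(\XX)$ is the left hand side $\Ktop_*$ of the Baum--Connes conjecture. Periodic cyclic homology is no longer the right target, even when $M$ is a point. Burghelea's computation \cite{Bur} of $HP_*(\cc G)$ contains an additional term for each conjugacy class of infinite order, and these terms can be non-zero for groups of type $F_\infty$ \cite{EM}. Puschnigg \cite{Pus02,Pus03,Pus16} found that the local cyclic homology $HL_*$ of the Banach algebra $\ell^1(G)$ gives exactly $\Ktop_*(G)\otimes\cc$ when $G$ is hyperbolic or non-positively curved. His proofs depend on the geometry of those groups.

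The purpose of this paper is to show that no hypothesis on the group is needed, and that coefficients and twists may be added. Let
$$\mu:\Ktop_*(G;A)\to K_*(\ell^1(G,A))$$
be the Bost assembly map \cite{Laf}. Our main result is the following.

\begin{them}\label{thm:main}
Let $G$ be a countable discrete group and $A$ a separable $G$-$C^*$-algebra. Assume that $A\rtimes H$ belongs to the bootstrap class for each finite subgroup $H$ of $G$, as is the case when $A$ is of type I. Then the composition
$$\Ktop_*(G;A)\otimes\cc\stackrel{\mu}{\longrightarrow}K_*(\ell^1(G,A))\otimes\cc\stackrel{\ch}{\longrightarrow}HL_*(\ell^1(G,A))$$
is an isomorphism.
\end{them}

An $S^1$-gerbe $\alpha$ over $[M/G]$ is represented by a $G$-equivariant bundle of algebras of compact operators over $M$ \cite{KMRW}. Write $A_\alpha$ for its algebra of $C_0$-sections.

\begin{cor}\label{cor:main}
Let $G$ be any countable discrete group.
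\begin{itemize}
\item[(a)] If $(g)$ runs over the conjugacy classes of finite order and $Z_g$ is the centralizer of $g$, then
$$HL_i(\ell^1(G))\cong\bigoplus_{(g)}\ \bigoplus_{k\in\zz}H_{i+2k}(Z_g,\cc).$$
\item[(b)] For every $G$-manifold $M$ and every $S^1$-gerbe $\alpha$ over $[M/G]$,
$$HL_*(\ell^1(G,A_\alpha))\cong \Ktop_*(G;A_\alpha)\otimes\cc .$$
If the action is proper, this group is $H^*_c([M/G],\alpha)$. If the action is arbitrary and $\underline EG$ can be taken to be a cocompact $G$-manifold $Z$, it is $H^*_c([(T^*Z\times M)/G],\alpha)$.
\end{itemize}
\end{cor}

We deduce Theorem \ref{thm:main} from a vanishing theorem for Banach algebras.

\begin{them}\label{thm:vanishing}
Let a countable group $G$ act isometrically on a Banach algebra $A$. If $HL_*(\ell^1(H,A))=0$ for every finite subgroup $H$, then $HL_*(\ell^1(G,A))=0$.
\end{them}

The closest earlier results valid for all groups are OpenAI's recent proofs of the Bass conjecture \cite{OAI1} and of its $\ell^1$-version \cite{OAI2}. They concern the degree zero component of the Chern character of an idempotent, whereas Theorem \ref{thm:main} determines the entire target of the Chern character; see Remark \ref{rmk:bass}. For the periodic cyclic homology of crossed products and \'etale groupoids, see Nistor \cite{Nis}, Brylinski--Nistor \cite{BN}, Crainic \cite{Cra} and Ponge \cite{Pon}.

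The proof views cyclic chains as chains on a loop space, on which the periodicity operator acts as an Euler class \cite{Bur,Nis}. The principle that chains with essentially bounded letters cannot detect high powers of this class is, as we understand it, the one behind \cite{OAI1,OAI2}; no result of those papers is used. We apply the localization argument of Berline--Vergne \cite{BV} and Bismut \cite{Bis} to simplicial differential forms in the sense of Dupont \cite{Dup}. The main new ingredient is Proposition \ref{prop:connection}. It provides a one-form of very small curvature which is positive on the generator of rotations, except on loops that remain essentially in a bounded set. Its construction borrows from Gromov's smoothing of measures \cite{Gro} and from Maurey's empirical method \cite{Pis}.

Section 2 collects the facts we need about local cyclic homology. The one-form is constructed in Section 3. In Section 4 we let differential forms act on cyclic chains and prove the theorems.

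Theorem \ref{thm:main} splits $K_*(\ell^1(G,A))\otimes\cc$ as the direct sum of $\Ktop_*(G;A)\otimes\cc$ and the kernel of $\ch$. The vanishing of this kernel is the rational Bost conjecture, which we do not prove. We make no claim about reduced $C^*$-algebras.

\section{Cyclic homology of Banach crossed products}

\subsection{Local cyclic homology}

Let $B$ be a Banach algebra. A \emph{disk} is a closed absolutely convex subset. A compact disk $S$ is the unit ball of a Banach space $B_S\subset B$. On tensors $a_0\otimes\cdots\otimes a_n$ we use the standard faces $d_i$ and the operators
$$b=\sum_{i\le n}(-1)^id_i,\qquad b'=\sum_{i<n}(-1)^id_i,\qquad N=\sum_{i\le n}\lambda^i,$$
where $\lambda$ is $(-1)^n$ times the permutation that moves $a_n$ to the front.

Let $CE_S$ be the Banach space of pairs $(x,y)$ of sequences with $x_n,y_n$ in the projective tensor power $B_S^{\hat\otimes(n+1)}$ and
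$$\sum_{n\ge0}\frac{\|x_n\|+\|y_n\|}{\half n!}<\infty .$$
Give $x_n$ the parity of $n$ and $y_n$ the opposite parity. The differential
\begin{equation}\label{eq:partial}
\partial(x,y)=(bx+(1-\lambda)y,\;Nx-b'y)
\end{equation}
maps $CE_S$ boundedly into $CE_{S'}$ for some larger compact disk $S'$. The \emph{local cyclic homology} $HL_*(B)$ is the homology of the inductive limit of vector spaces $CE(B)=\varinjlim CE_S$. This is Connes' entire complex \cite{Con}, with compact sets in place of bounded ones.

The following results of Puschnigg \cite{Pus01,Pus03} are used in the generality given to them by Meyer \cite[Chapters 5--7]{Mey07}.

\begin{them}\label{thm:HL}
\begin{itemize}
\item[(a)] $HL_*$ is invariant under continuous homotopies. It has six-term exact sequences for extensions with a bounded linear section.
\item[(b)] For a non-empty countable set $I$, a corner embedding of $B$ in the matrix algebra $\ell^1(I\times I)\hat\otimes B$ induces an isomorphism on $HL_*$.
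\item[(c)] Let $B_1\subset B_2\subset\cdots\subset B$ be Banach algebras, with bounded inclusions. Suppose that there are bounded linear maps $B\to B_j$ converging pointwise to the identity of $B$. Suppose also that, for every compact subset of some $B_i$, its joint spectral radius in $B_j$ tends to its joint spectral radius in $B$ as $j\to\infty$. Then $\varinjlim HL_*(B_j)\cong HL_*(B)$.
\item[(d)] There is a natural Chern character $\ch:K_*(B)\otimes\cc\to HL_*(B)$. On separable $C^*$-algebras, $HL_*$ factors through $KK$, and $\ch$ is an isomorphism on the bootstrap class.
\end{itemize}
\end{them}

\subsection{Crossed products}

Fix a countable group $G$ with generators $s_1,s_2,\dots$. Give $s_j^{\pm1}$ the weight $3j$, let $|g|$ be the least weight of a word representing $g$, and put $d(x,y)=|x^{-1}y|$. Then $\sum_g2^{-|g|}\le\sum_k(2/7)^k<2$. Hence
\begin{equation}\label{eq:growth}
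\text{a ball of radius $R$ in $G$ has at most $2^{R+1}$ elements.}
\end{equation}

Let $G$ act isometrically on a Banach algebra $A$, and put $B=\ell^1(G,A)$. For $\rho\ge0$ let $B^\rho$ be the Banach algebra of the elements $a=\sum a_gu_g$ with $\|a\|_\rho=\sum e^{\rho|g|}\|a_g\|<\infty$. The next reduction is the one used in \cite{Pus02}.

\begin{lem}\label{lem:weights}
Every class in $HL_*(B)$ comes from $HL_*(B^\rho)$ for some $\rho>0$.
\end{lem}
\begin{proof}
Apply Theorem \ref{thm:HL}(c) to the algebras $B^{1/j}$. The linear maps are truncations to finite subsets of $G$. The condition on spectral radii follows from H\"older's inequality $\|a\|_{s\rho}\le\|a\|_0^{1-s}\|a\|_\rho^s$, $0<s<1$.
\end{proof}

Call a disk $S\subset B^\rho$ \emph{graded} if it is generated by homogeneous elements $au_g$. In that case $B_S$ is the $\ell^1$-sum of its homogeneous parts.

Every compact set $K\subset B^\rho$ lies in a graded compact disk. Indeed, choose a proper function $\omega>0$ on $G$ with $\sum\omega(g)\|a_gu_g\|_\rho\le1$ on $K$, and numbers $\eps_g>0$ of sum $1$. The elements $2a_gu_g/(\omega(g)\|a_gu_g\|_\rho+\eps_g)$, for $a\in K$ and $g\in G$, form a precompact set, and the disk they generate contains $K$.

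\subsection{The complex attached to a $G$-set}

For $\sigma=(g_0,\dots,g_n)\in G^{n+1}$ we write
$$g_\sigma=g_0\cdots g_n,\qquad \ell=\ell(\sigma)=\sum|g_i| .$$
Extend $(g_i)$ periodically to $i\in\zz$, and define the \emph{vertices} of $\sigma$ by $x_{-1}=1$ and $x_i=x_{i-1}g_i$. Thus $x_{i+n+1}=g_\sigma x_i$. The face $d_i$ removes the vertex $x_i$.

For a countable $G$-set $X$ put $B(X)=\ell^1(G,\ell^1(X,A))$, where $\ell^1(X,A)$ has the pointwise product. For $\xi\in X$ with $g_\sigma\xi=\xi$, set $\xi_i=x_i^{-1}\xi$. A tensor $c=a_0u_{g_0}\otimes\cdots\otimes a_nu_{g_n}$ then has the lift
\begin{equation}\label{eq:lift}
c_\xi=\delta_{\xi_{-1}}a_0u_{g_0}\otimes\delta_{\xi_0}a_1u_{g_1}\otimes\cdots\otimes\delta_{\xi_{n-1}}a_nu_{g_n}.
\end{equation}
These are the homogeneous tensors over $B(X)$ whose factors are cyclically composable. They define a subcomplex $CE(X)$ of $CE(B(X))$. The other homogeneous tensors define a complementary subcomplex. (Here one uses disks graded by $X\times G$.) A $G$-map $X\to X'$ induces a chain map $CE(X)\to CE(X')$, and $CE(\mathrm{pt})=CE(B)$.

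\begin{lem}\label{lem:local}
Under the hypothesis of Theorem \ref{thm:vanishing}, $CE(X)$ is acyclic whenever $X$ has finite stabilizers and finitely many orbits.
\end{lem}
\begin{proof}
We may assume that $X=G/H$ with $H$ finite. Choose coset representatives $r_i$, $i\in I$. The map sending $\delta_{r_iH}\,a\,u_{r_ihr_j^{-1}}$ to $e_{ij}\otimes r_i^{-1}(a)u_h$ is an isomorphism from $B(X)$ onto $\ell^1(I\times I)\hat\otimes\ell^1(H,A)$. By Theorem \ref{thm:HL}(b), $CE(B(X))$ is acyclic, and hence so is its direct summand $CE(X)$.
\end{proof}

\section{Connections on the loop space}

This section involves only the group $G$. Its goal is Proposition \ref{prop:connection}.

\subsection{Loop forms}

Let
$$E_n=\{\theta\in\rr^{n+1}\mid\theta_0\le\theta_1\le\cdots\le\theta_n\le\theta_0+1\}.$$
Put $\theta_{i+n+1}=\theta_i+1$ and $t_i=\theta_{i+1}-\theta_i$. The group $\rr$ acts on $E_n$ by translating all coordinates. The quotient is the simplex $\Delta^n$, with barycentric coordinates $t_0,\dots,t_n$. Define $\partial_i:E_{n-1}\to E_n$ by repeating $\theta_i$ if $i<n$, and by appending $\theta_0+1$ if $i=n$. Define $z:E_n\to E_n$ by $z(\theta)=(\theta_1,\dots,\theta_{n+1})$.

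Let $\Omega_n$ be the algebra of smooth translation invariant forms on $E_n$. The maps $\partial_i^*$ and $z^*$ satisfy the relations of the faces and the cyclic permutation of a cyclic module. Let $\iota$ be contraction with the vector $(1,\dots,1)$, and put
$$D=d+\iota .$$
Then $D^2=0$ on $\Omega_n$. At a point of $E_n$, we write $\|\eta\|$ for the sum of the absolute values of the coefficients of $\eta$ in the basis $d\theta_{i_1}\wedge\cdots\wedge d\theta_{i_q}$, $0\le i_1<\cdots<i_q\le n$. This norm is submultiplicative.

The faces and the cyclic permutation act on the pairs $(\xi,\sigma)$ which label the tensors \eqref{eq:lift}. Both $d_n$ and the cyclic permutation replace $\xi$ by $g_n\xi$.

\begin{defn}
A \emph{loop form over $X$} is a family $\eta_{\xi,\sigma}\in\Omega_n$, indexed by $n\ge0$, $\sigma\in G^{n+1}$ and $\xi\in X^{g_\sigma}$, with two properties. For each $\sigma$, only finitely many $\eta_{\xi,\sigma}$ are non-zero. The pull-back of $\eta_{\xi,\sigma}$ by $\partial_i$, resp.\ $z$, is the form attached to the $i$-th face, resp.\ the cyclic permutation, of $(\xi,\sigma)$. When $X$ is a point we speak simply of a loop form.
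\end{defn}

A pair $(\sigma,\theta)$ defines a path $\gamma:\rr\to G$ by $\gamma(s)=x_i$ for $\theta_i\le s<\theta_{i+1}$. It satisfies $\gamma(s+1)=g_\sigma\gamma(s)$. The identifications given by the faces and the cyclic permutation change $\gamma$ at most by a left translation. Therefore formulas in $\gamma$ that are invariant under $G$ and under translation of time define loop forms.

For a compactly supported smooth probability density $\varphi$ on $\rr$, put
$$\mu_s=\mu_s^\varphi=\int\varphi(s'-s)\,\delta_{\gamma(s')}\,ds' .$$
This finitely supported probability measure on $G$ depends smoothly on $(s,\theta)$. We have $\mu_{s+1}=g_\sigma\mu_s$ and
\begin{equation}\label{eq:dmu}
d\mu_s=-\sum_{i\in\zz}\varphi(\theta_i-s)\,(\delta_{x_i}-\delta_{x_{i-1}})\,d\theta_i,\qquad \iota\,d\mu_s=-\frac{\partial\mu_s}{\partial s}.
\end{equation}

\subsection{Partitions of unity}

The functions of a finitely supported measure $\mu$ considered below are smooth on $\rr^E$ for each finite $E\subset G$. For such a function $\Phi$ put
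$$|\nabla\Phi|(\mu)=\sup_{x\ne x'}\frac{|d\Phi_\mu(\delta_x-\delta_{x'})|}{d(x,x')} .$$
A \emph{partition} is a $G$-equivariant family $(q_\nu)$ of such functions, indexed by a $G$-set, with $q_\nu\ge0$ and $\sum q_\nu=1$, and with only finitely many members non-zero on each $\rr^E$. Its \emph{slope} is the supremum of $\sum_\nu|\nabla q_\nu|(\mu)$ over probability measures $\mu$.

For an integer $R\ge1$ put
$$k_R(x,y)=\max\Big(0,1-\frac{d(x,y)}R\Big),\qquad f_y(\mu)=\sum_xk_R(x,y)\mu(x),$$
and let $f(\mu)$ be the function $y\mapsto f_y(\mu)$. For a probability measure $\mu$ we have
\begin{equation}\label{eq:f}
0\le f_y\le1,\qquad\sum_yf_y\le2^{R+1},\qquad|\nabla f_y|\le 1/R .
\end{equation}
In this subsection and the next, $0<\eps\le1/10$ and $C$ denotes an absolute constant.

Our first partition selects a point where $f(\mu)$ is nearly maximal. Its slope does not depend on $R$.

\begin{lem}\label{lem:max}
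There is a partition $(\pi_y)$, indexed by $G\sqcup\{*\}$ and of slope at most $8\eps^{-4}$, such that every probability measure $\mu$ satisfies
$$\sum_{y\in G}\pi_y(\mu)f_y(\mu)\ge\|f(\mu)\|_\infty-3\eps .$$
\end{lem}
\begin{proof}
Let $p=2\lceil R/\eps^2\rceil$ and $\Sigma=\eps^p+\sum f_y^p$. Put $\pi_y=f_y^p/\Sigma$ and $\pi_*=\eps^p/\Sigma$. Separating the terms with $f_y\ge\eps/2$ from the others gives
$$\sum f_y^{p-1}\le\frac2\eps\sum f_y^p+(\eps/2)^{p-2}2^{R+1}\le\eps^{-2}\Sigma .$$
So the slope is at most $2p/(R\eps^2)\le8\eps^{-4}$.

Let $a=\|f\|_\infty$. We may assume that $a>3\eps$. The total weight of $*$ and of the $y$ with $f_y\le a-\eps$ is at most
$$3^{-p}+2^{R+1}(1-\eps)^{p-1}/\eps\le\eps .$$
Hence $\sum\pi_yf_y\ge(1-\eps)(a-\eps)\ge a-2\eps$.
\end{proof}

Our second partition approximates the whole function $f(\mu)$. Although a ball of radius $R$ may be exponentially large, the slope is only polynomial in $R$.

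\begin{lem}\label{lem:maurey}
There are a partition $(q_\nu)$ of slope at most $CR^3\eps^{-10}$ and an equivariant family of functions $f^\nu:G\to[0,1]$ such that every probability measure $\mu$ satisfies
$$\sum_\nu q_\nu(\mu)\,\|f^\nu-f(\mu)\|_\infty\le9\eps .$$
\end{lem}
\begin{proof}
Put
$$\Lambda=\log(2^{4R+3}/\eps),\qquad m=\lceil\Lambda/\eps^2\rceil,\qquad T=m\Lambda/\eps,\qquad p=2\lceil3T\rceil .$$
The index set is $(G\sqcup\{*\})^m$. For $\nu=(\nu_1,\dots,\nu_m)$ let $f^\nu=\frac1m\sum_jk_R(\nu_j,\cdot)$, where $k_R(*,\cdot)=0$. Let $\tilde f$ be defined like $f$, with $3R$ in place of $R$. Set $\omega_*=1$, and for $x\in G$ set $\omega_x=\tilde f_x^{\,p}/(\tilde f_x^{\,p}+\eps^p)$. Define
$$\omega_\nu=\prod_j\omega_{\nu_j},\qquad \Delta_\nu=\Big(\eps^p+\sum_y(f_y-f_y^\nu)^p\Big)^{1/p},\qquad q_\nu=\frac{\omega_\nu e^{-T\Delta_\nu}}{\Sigma},$$
where $\Sigma$ is the normalizing sum. Since $\omega_x\le\tilde f_x/\eps$, we have
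\begin{equation}\label{eq:totalweight}
\sum_\nu\omega_\nu\le(1+2^{3R+1}/\eps)^m\le2^{-m}e^{m\Lambda}.
\end{equation}

We first find one good index. Call $x\in G$ heavy if $\tilde f_x\ge\eps$; there are at most $2^{3R+1}/\eps$ heavy points. Draw $\nu_1,\dots,\nu_m$ independently from $\mu$, and replace those that are not heavy by $*$. If $d(x,y)<R$, then $\tilde f_x\ge f_y/3$. So the expectation of $f^\nu_y$ equals $f_y$ when $f_y\ge3\eps$, and it always lies in $[0,f_y]$. At most $2^{4R+2}/\eps$ points $y$ lie within distance $R$ of a heavy point, and $f^\nu$ vanishes at all other points. By Hoeffding's inequality, the probability that some $f_y^\nu$ differs from its expectation by more than $\eps$ is at most $e^{\Lambda-2m\eps^2}<1$.

Hence there is an index $\nu^0$ with $\omega_{\nu^0}\ge2^{-m}$ and $\|f^{\nu^0}-f\|_\infty\le4\eps$. It satisfies
$$\Delta_{\nu^0}^p\le\eps^p+(4\eps)^{p-1}2^{R+2}\le(8\eps)^p .$$
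Jensen's inequality and \eqref{eq:totalweight} now give
$$\exp\Big(T\sum q_\nu\Delta_\nu\Big)\le\sum q_\nu e^{T\Delta_\nu}=\frac{\sum\omega_\nu}{\Sigma}\le e^{m\Lambda+8\eps T}=e^{9\eps T}.$$
This proves the approximation property, because $\|f^\nu-f\|_\infty\le\Delta_\nu$.

It remains to estimate the slope, which is at most $2\Sigma^{-1}\sum|\nabla(\omega_\nu e^{-T\Delta_\nu})|$. The triangle inequality in $\ell^p$ gives $|\nabla\Delta_\nu|\le2^{(R+2)/p}\le2$. If $\tilde f_x\ge\eps/2$, then $|\nabla\omega_x|\le2p\,\omega_x/\eps$. The sum of $|\nabla\omega_x|$ over the remaining $x$ is at most
$$p\,\eps^{-p}\sum_{\tilde f_x<\eps/2}\tilde f_x^{\,p-1}\le p\,\eps^{-2}2^{3R+3-p}.$$
The index $(*,\dots,*)$ shows that $\Sigma\ge e^{-2T}$. Both $\sum\omega_\nu$ and $2^{3R+3}$ are at most $e^T$. So the slope is at most
$$2\big(2T+2mp/\eps+mp\,\eps^{-2}e^{4T}2^{-p}\big)\le Cmp\,\eps^{-2}\le CR^3\eps^{-10}.\qedhere$$
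\end{proof}

\subsection{Curvature estimates}

For a two-form $\omega$ at a point of $E_n$, define its \emph{cost} by
$$c(\omega)=\log\|e^\omega\|=\log\sum_k\frac{\|\omega^k\|}{k!}.$$
Two-forms commute, so $c(\omega+\omega')\le c(\omega)+c(\omega')$. Also $c(s\omega)\le c(\omega)$ for $|s|\le1$.

\begin{lem}\label{lem:det}
Let $l_0,\dots,l_n\ge0$ have sum $L$. Let $(\mathcal Z,\varrho)$ be a measure space of mass at most $a$. Let $v_\zeta,v'_\zeta$ $(\zeta\in\mathcal Z)$ be measurable families of covectors whose $i$-th coefficients have absolute value at most $l_i$.
\begin{itemize}
\item[(a)] If $\omega=\int v_\zeta\wedge v'_\zeta\,d\varrho(\zeta)$, then $c(\omega)\le4a^{1/2}L$.
\item[(b)] If $\omega=\iint K(\zeta,\zeta')\,v_\zeta\wedge v_{\zeta'}\,d\varrho(\zeta)d\varrho(\zeta')$ with $|K|\le1$, then $c(\omega)\le4(aL)^{4/5}$.
\end{itemize}
\end{lem}
\begin{proof}
By Hadamard's inequality and $j^j\le e^jj!$, a product of $j$ such covectors has norm at most
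$$j^{j/2}\sum_{i_1<\cdots<i_j}l_{i_1}\cdots l_{i_j}\le\frac{j^{j/2}L^j}{j!}\le\frac{e^{j/2}L^j}{(j!)^{1/2}}.$$
In case (a) this gives $\|\omega^k\|/k!\le(eaL^2)^k/(k!)^2$. Hence $\|e^\omega\|\le\exp(2\sqrt{ea}\,L)$.

In case (b) we may take $K$ antisymmetric. Antisymmetrizing in the $2k$ variables of integration, we find
$$\frac{\omega^k}{k!}=\frac{2^k}{(2k)!}\int\mathrm{Pf}\big(K(\zeta_i,\zeta_j)\big)\,v_{\zeta_1}\wedge\cdots\wedge v_{\zeta_{2k}}\,d\varrho^{\otimes2k}.$$
By Hadamard's inequality again, the Pfaffian has absolute value at most $(2k)^{k/2}\le e^{k/2}((2k)!)^{1/4}$. As $2e^{3/2}<9$, we obtain $\|\omega^k\|/k!\le(3aL)^{2k}/((2k)!)^{5/4}$. Conclude with the inequality $\sum_jx^j/(j!)^{5/4}\le\exp(\frac54x^{4/5})$.
\end{proof}

Let $\varphi$ be a density as above and let $w>0$. Let $(q_\nu)$ be a partition, and $(F_\nu)$ an equivariant family of functions with the same index set. Define
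\begin{equation}\label{eq:beta}
\beta=\sum_\nu\int_0^1ds\int_s^{s+w}ds'\;q_\nu(\mu_s)\;d\big(F_\nu(\mu_{s'})\big).
\end{equation}
After summation over $\nu$ the inner integral is $1$-periodic in $s$, so $\beta$ is a loop one-form. By \eqref{eq:dmu},
\begin{align}
\iota\beta&=\sum_\nu\int_0^1q_\nu(\mu_s)\big(F_\nu(\mu_s)-F_\nu(\mu_{s+w})\big)\,ds,\label{eq:iotabeta}\\
d\beta&=\sum_\nu\int_0^1ds\int_s^{s+w}ds'\;d\big(q_\nu(\mu_s)\big)\wedge d\big(F_\nu(\mu_{s'})\big),\label{eq:dbeta}\\
\|\beta\|&\le w\,\ell\,\sup_{\nu,\mu}|\nabla F_\nu|(\mu).\label{eq:normbeta}
\end{align}
We use two instances of this construction.
\begin{itemize}
\item $\beta^{I}(\varphi,w,\eps)$ uses the partition of Lemma \ref{lem:max}, with $F_y=f_y$ and $F_*=0$.
\item $\beta^{II}(\varphi,w,\eps)$ uses the partition of Lemma \ref{lem:maurey}, with $F_\nu=-\sum_{\nu'}\|f^\nu-f^{\nu'}\|_\infty\,q_{\nu'}$.
\end{itemize}
Put
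$$H(\varphi)=\int_0^1\|f(\mu_s^\varphi)\|_\infty\,ds,\qquad\varphi^+(s)=\tfrac12\big(\varphi(s)+\varphi(s-w)\big).$$
The number $H(\varphi)$ measures how concentrated the path is on the time scale of $\varphi$. Both forms detect the loss of concentration when this time scale is doubled.

\begin{lem}\label{lem:elementary}
Let $\kappa\ge1$.
\begin{itemize}
\item[(a)] We have $\iota\beta^{I}\ge2\big(H(\varphi)-H(\varphi^+)\big)-6\eps$ and
$$\iota\beta^{II}\ge\int_0^1\|f(\mu_s)-f(\mu_{s+w})\|_\infty\,ds-36\eps\ge2\big(H(\varphi)-H(\varphi^+)\big)-36\eps .$$
\item[(b)] Suppose that $w\le2$ is an integral power of $2$, that $\varphi$ is supported in $[0,2w]$, and that $\varphi\le1/w$. Then
$$c(\kappa\,d\beta^{I})\le C\eps^{-2}(\kappa/R)^{1/2}\,\ell,\qquad c(\kappa\,d\beta^{II})\le C\big(\kappa^{1/2}R^3\eps^{-10}\,\ell\big)^{4/5}w^{-1/5}.$$
\item[(c)] For arbitrary $\varphi$ and $w$ we have $c(\kappa\,d\beta^{II})\le C'\ell^{4/5}$, with $C'$ independent of $(\sigma,\theta)$.
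\end{itemize}
\end{lem}
\begin{proof}
(a) The measure attached to $\varphi^+$ is $\mu^+_s=\frac12(\mu_s+\mu_{s+w})$. Hence
$$f(\mu_s)-f(\mu_{s+w})=2\big(f(\mu_s)-f(\mu_s^+)\big).$$
The first inequality now follows from \eqref{eq:iotabeta} and Lemma \ref{lem:max}. By Lemma \ref{lem:maurey}, the sum $\sum q_\nu(\mu)q_{\nu'}(\mu')\|f^\nu-f^{\nu'}\|_\infty$ differs from $\|f(\mu)-f(\mu')\|_\infty$ by at most $18\eps$. This gives the second inequality. The third is the triangle inequality.

(b) For each integer $j$ with $0\le jw<1$, let $\omega_j$ be the part of \eqref{eq:dbeta} with $s\in[jw,(j+1)w]$. There are at most $2/w$ such parts. Let $l_i$ be $|g_i|$ times the number of points of $\theta_i+\zz$ in $[jw,(j+4)w)$, and put $L_j=\sum_il_i$. Then $\sum_jL_j\le8\ell$.

For $s\in[jw,(j+2)w]$ and any function $\Phi$, formula \eqref{eq:dmu} shows that
$$d\big(\Phi(\mu_s)\big)=w^{-1}|\nabla\Phi|(\mu_s)\,v,$$
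where the $i$-th coefficient of the covector $v$ is at most $l_i$ in absolute value. For $\beta^I$, Lemma \ref{lem:det}(a) therefore applies to $\kappa\omega_j$ with $a=8\kappa\eps^{-4}/R$. For $\beta^{II}$, Lemma \ref{lem:det}(b) applies with $\zeta=(s,\nu)$, $s\in[jw,(j+2)w]$, and the measure $\kappa^{1/2}w^{-1}|\nabla q_\nu|(\mu_s)\,ds$. This measure has mass at most $C\kappa^{1/2}R^3\eps^{-10}$. Now sum over $j$, using $\sum_jL_j^{4/5}\le(8\ell)^{4/5}(2/w)^{1/5}$ in the second case.

(c) Apply Lemma \ref{lem:det}(b) in the same way to the whole of \eqref{eq:dbeta}, with $s\in[0,1+w]$ and with $l_i$ a constant multiple of $|g_i|$.
\end{proof}

\subsection{A connection with small curvature}

For an interval $I$ of length $2$ put
$$V_R(I)=\min_{y\in G}\int_I\min\Big(1,\frac{d(\gamma(s),y)}R\Big)\,ds .$$
We now add the above forms over all dyadic time scales. The form $\beta^I$ costs a small multiple of $\ell$ at every scale, so we use it only on the first $O(\log R)$ scales. After these, the factor $w^{-1/5}$ makes the costs of the forms $\beta^{II}$ small and summable.

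\begin{prop}\label{prop:oneradius}
Let $\kappa\ge1$ and $0<\delta\le1$. For every sufficiently large $R$ there is a loop one-form $\beta_R$ such that
\begin{itemize}
\item[(a)] $\beta_R$ vanishes on $\sigma$ if $\ell(\sigma)\le\sqrt R$;
\item[(b)] $\iota\beta_R\ge V_R(I)-\delta$ for every interval $I$ of length $2$;
\item[(c)] $\log(1+\|\beta_R\|)+c(\kappa\,d\beta_R)\le\delta\ell$.
\end{itemize}
\end{prop}
\begin{proof}
Let $\eps=\delta/100$ and $J=\lceil20\log_2R\rceil$, and assume that $R\ge80/\eps$. Fix a smooth function $\varphi\ge0$, supported in $[0,5/4]$, whose integer translates add up to $1$. For $0\le j\le m$ put
$$w_{m,j}=2^{j+2-m},\qquad\varphi_{m,j}(s)=\frac1{w_{m,j}}\sum_{0\le i<2^j}\varphi\Big(\frac s{w_{m,0}}-i\Big).$$
For $j<m$, the pair $(\varphi_{m,j},w_{m,j})$ satisfies the hypotheses of Lemma \ref{lem:elementary}(b), and $\varphi_{m,j}^+=\varphi_{m,j+1}$. Moreover $\varphi_{m,m}=1/4$ on $[1,4]$, so that $4(1-H(\varphi_{m,m}))\ge V_R([2,4])$. Define
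$$\beta^{(m)}=2\sum_{0\le j<\min(J,m)}\beta^{I}(\varphi_{m,j},w_{m,j},\eps/J)+2\sum_{J\le j<m}\beta^{II}(\varphi_{m,j},w_{m,j},\eps/j^2).$$
In particular $\beta^{(0)}=0$. Adding the inequalities of Lemma \ref{lem:elementary}(a) gives
\begin{equation}\label{eq:telescope}
\iota\beta^{(m)}\ge V_R([2,4])-4\big(1-H(\varphi_{m,0})\big)-84\eps .
\end{equation}

The initial scale $m$ has to be chosen compatibly with faces, and so we read it off the path. With $\mu_s$ attached to $\varphi_{m,0}$, consider the smooth loop function
$$a_m=\int_0^1\sum_{x,x'}\big(1-k_R(x,x')\big)\mu_s(x)\mu_s(x')\,ds .$$
We have $\|f(\mu)\|_\infty\ge\sum_x\mu(x)f_x(\mu)$, and the mean length of the path over a time interval of duration $2w_{m,0}$ is $2w_{m,0}\ell$. Together with \eqref{eq:dmu}, this gives
$$1-H(\varphi_{m,0})\le a_m\le2^{3-m}\ell/R,\qquad\|da_m\|\le2\ell/R .$$
Choose a smooth function $\vartheta:\rr\to[0,1]$ equal to $0$ below $\eps$ and to $1$ above $2\eps$. Choose a smooth function $\chi\ge0$, supported in $(-1,1)$, whose integer translates add up to $1$. Put
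$$W=1+\sum_{m\ge0}2^{m+1}\vartheta(a_m),\qquad\beta_R=\sum_{m\ge0}\chi(\log_2W-m)\,\beta^{(m)} .$$
Both sums are finite for each $\sigma$. If $\ell\le\eps R/8$, then $W=1$ and $\beta_R=0$. This proves (a), and also (c) for such $\sigma$.

At a given point at most two indices $m$ contribute to $\beta_R$, and they satisfy $W/2<2^m<2W$. For these, $\vartheta(a_m)<1$ and thus $a_m<2\eps$. So \eqref{eq:telescope} gives $\iota\beta_R\ge V_R([2,4])-92\eps$. Since $\iota\beta_R$ is translation invariant, (b) follows.

Now let $\ell>\eps R/8$. Then $W\le40\ell/(\eps R)$. The contributing indices therefore satisfy $2^m\le\ell$, and $w_{m,j}^{-1}\le2^{-j}\ell$. By Lemma \ref{lem:elementary}(b),
$$\frac{c(\kappa\,d\beta^{(m)})}{\ell}\le CJ^3\eps^{-2}(\kappa/R)^{1/2}+C\kappa^{2/5}R^{12/5}\eps^{-8}\sum_{j\ge J}j^{16}2^{-j/5}.$$
The right hand side tends to $0$ as $R\to\infty$, because $2^{-J/5}\le R^{-4}$.

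The remaining part of $d\beta_R$ is the product of $dW$ with a one-form. Its square is zero, so its cost is the logarithm of one plus its norm. By \eqref{eq:normbeta} and the bounds $R\le8\ell/\eps$ and $2^m\le\ell$, this norm and $\|\beta_R\|$ are bounded by a polynomial in $\ell$ which depends only on $\eps$. As $\ell>\eps R/8$, the logarithms are at most $\eps\ell$ for large $R$, even after the norms are multiplied by $\kappa$. This proves (c).
\end{proof}

We can now describe the region to which cyclic homology will be localized.

\begin{prop}\label{prop:connection}
Let $\kappa\ge1$ and $\rho>0$. There exist a loop one-form $\beta$, constants $C$ and $R_0$, a non-decreasing unbounded function $\psi:[0,\infty)\to[0,\infty)$, and a loop function $(\tilde\chi_Y)$ with values in $[0,1]$ over the $G$-set of non-empty finite subsets $Y\subset G$, with the following properties.
\begin{itemize}
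\item[(a)] $(1+\|\beta\|)\,\|e^{\kappa\,d\beta}\|\le Ce^{\rho\ell}$.
\item[(b)] $\|d\tilde\chi_Y\|\le C\ell$, and $d\tilde\chi_Y$ vanishes wherever $\tilde\chi_Y$ does. For each $\sigma\in G^{n+1}$, at most $C(n+1)$ of the $\tilde\chi_Y$ are not identically zero.
\item[(c)] At each point where $\iota\beta\le1/20$ we have $\sum_Y\tilde\chi_Y\ge1/2$. The sets $Y$ with $\tilde\chi_Y\neq0$ at that point lie in one ball of radius $2R_0$, and each of their elements $y$ satisfies $\sum_{i=0}^nt_i\,\psi(d(x_i,y))\le1$.
\end{itemize}
\end{prop}
\begin{proof}
Choose $\delta_0,\delta_1,\ldots>0$ with sum at most $\min(\rho/2,1/100)$. Choose $R_0<R_1<\cdots$ so that Proposition \ref{prop:oneradius} applies to $(\kappa,\delta_l,R_l)$. From now on $f$ and $\beta^{II}$ are formed with the radius $R_0$, and $\mu_s$ is attached to a fixed density $\varphi\le2$ supported in $[0,1]$. With $Q=2^{2R_0+1}$, set
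$$\beta=\sum_{l\ge0}\beta_{R_l}+\sum_{m=1}^Q\beta^{II}\Big(\varphi,m,\frac1{3600\,Q}\Big),\qquad\psi(r)=\#\{l\mid5R_l\le r\}.$$
The first sum is finite for each $\sigma$. Part (a) follows from Proposition \ref{prop:oneradius}(c), Lemma \ref{lem:elementary}(c) and \eqref{eq:normbeta}.

Let $\vartheta:\rr\to[0,1]$ be smooth, equal to $0$ below $1/2$ and to $1$ above $3/5$. When $g_\sigma Y=Y$, put
$$\tilde\chi_Y=\int_0^1\prod_{y\in Y}\vartheta\big(f_y(\mu_s)\big)\,ds ,$$
and put $\tilde\chi_Y=0$ otherwise. The integrand is periodic, so this is a loop function, and we may integrate over $[\theta_0,\theta_0+1]$ instead. Two points at which $f(\mu_s)>1/2$ are less than $2R_0$ apart. Hence, if $\tilde\chi_Y$ is not identically zero, $Y$ lies within distance $3R_0$ of one of $x_0,\dots,x_{2n+1}$. Part (b) now follows from \eqref{eq:dmu} and the fact that $\vartheta'$ vanishes wherever $\vartheta$ does.

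Suppose that $\iota\beta\le1/20$, and let $I=[\theta_0,\theta_0+2]$. By Proposition \ref{prop:oneradius}(b) and Lemma \ref{lem:elementary}(a),
\begin{equation}\label{eq:tight}
\sum_lV_{R_l}(I)+\sum_{m=1}^Q\int_0^1\|f(\mu_s)-f(\mu_{s+m})\|_\infty\,ds\le\frac1{10}.
\end{equation}
Let $y_l$ attain the minimum in $V_{R_l}(I)$. The set of $s\in I$ with $d(\gamma(s),y_l)\ge R_l$ has measure at most $V_{R_l}(I)$. In particular $d(y_0,y_l)<R_0+R_l$.

If $f_y(\mu_s)>1/2$ for some $s\in[\theta_0,\theta_0+1]$, then during $I$ the path spends a time greater than $1/4$ within distance $R_0$ of $y$. Therefore $d(y,y_0)<2R_0$. For such a point $y$, the inequality $d(\gamma(s'),y)\ge5R_l$ implies $d(\gamma(s'),y_l)\ge R_l$. Thus
$$\sum_{i=0}^nt_i\,\psi(d(x_i,y))\le\int_I\psi\big(d(\gamma(s'),y)\big)\,ds'\le\sum_lV_{R_l}(I)\le1 .$$

It remains to bound $\sum\tilde\chi_Y$ from below. For every $s\in[\theta_0,\theta_0+1]$ we have $f_{y_0}(\mu_s)\ge1-2V_{R_0}(I)\ge4/5$. By \eqref{eq:tight}, the inequality $\sum_m\|f(\mu_s)-f(\mu_{s+m})\|_\infty\le1/5$ holds on a set of such $s$ of measure at least $1/2$. For these $s$, and with $g=g_\sigma$,
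$$f_{g^{-m}y_0}(\mu_s)=f_{y_0}(\mu_{s+m})\ge3/5\qquad(0\le m\le Q).$$
These $Q+1$ points $g^{-m}y_0$ lie in a ball of radius $2R_0$, so by \eqref{eq:growth} two of them coincide. Hence $g$ has order at most $Q$, and the points make up the whole orbit $Y=\langle g\rangle y_0$. This set is $g$-invariant and $\tilde\chi_Y\ge1/2$.
\end{proof}

\section{Non-commutative Chern character}

\subsection{Cyclic chains with coefficients in forms}

Let $C_n(X)$ be the algebraic span of the tensors \eqref{eq:lift}. The faces and the cyclic permutation act diagonally on $C_n(X)\otimes\Omega_n$. We form the associated Connes complex
$$\mathcal D=\bigoplus_n\big(C_n(X)\otimes\Omega_n\big)/(1-\lambda),\qquad\partial=b+(-1)^nD .$$
Let $\mathcal W\subset\mathcal D$ be spanned by the $c\otimes\eta$ in which $\eta$ is an affine function or a constant one-form.

\begin{lem}\label{lem:W}
The map $(x,y)\mapsto\sum_n\big(x_n\otimes d\theta_0+(-1)^ny_n\otimes t_n\big)$ identifies the complex of finite chains, with the differential \eqref{eq:partial}, with the subcomplex $\mathcal W$.
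\end{lem}
\begin{proof}
The cyclic group permutes each of the bases $(t_i)$ and $(d\theta_i)$ simply transitively, so the map is bijective. In $\mathcal D$ we have
\begin{align*}
b(c\otimes d\theta_0)&=bc\otimes d\theta_0,&D(c\otimes d\theta_0)&=c\otimes\textstyle\sum_it_i=Nc\otimes t_n,\\
b(c\otimes t_n)&=b'c\otimes t_{n-1},&D(c\otimes t_n)&=c\otimes(d\theta_0-d\theta_n)=(1-\lambda)c\otimes d\theta_0 .
\end{align*}
These identities give \eqref{eq:partial}.
\end{proof}

We next retract $\mathcal D$ onto $\mathcal W$. Let $P:E_n\to E_n$ send $\theta$ to the point with the same mean $\bar\theta=\frac1{n+1}\sum\theta_i$ at which all the $t_i$ are equal. The homotopy
$$H_u(\theta)=u\theta+(1-u)P\theta,\qquad0\le u\le1,$$
commutes with translations and with $z$, and it moves each coordinate by at most $1$. Let $h$ be $(-1)^n$ times its Poincar\'e homotopy operator, acting on $\mathcal D$. The Poincar\'e operator anticommutes with $\iota$. Hence $\partial_0=(-1)^nD$ satisfies $\partial_0h+h\partial_0=1-P^*$.

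The image of $P^*$ in $\Omega_n$ is spanned by $1$ and $d\bar\theta$. Since $h$ lowers the degree of forms, $bh$ and $hb$ are locally nilpotent. As in the perturbation lemma, put
$$\Pi=(1+hb)^{-1}P^*(1+bh)^{-1},\qquad h'=h(1+bh)^{-1}=(1+hb)^{-1}h .$$
From $b^2=0$ and $b\partial+\partial b=0$ we get
$$(1+hb)(\partial h'+h'\partial)(1+bh)=\partial h+h\partial=(1+hb)(1+bh)-P^* .$$
Therefore $\Pi=1-\partial h'-h'\partial$, and $\Pi$ is a chain map.

The operator $h$ kills functions and sends constant one-forms to affine functions. So it preserves $\mathcal W$, and $hbh=0$ on $\mathcal W$. It follows that $\Pi(\mathcal D)\subset\mathcal W$ and
\begin{equation}\label{eq:PiW}
\Pi=1-\partial h-h\partial\quad\text{on }\mathcal W .
\end{equation}
On $\mathcal W$, in degree $n$, the operator $h$ is a combination of the $n+1$ cyclic permutations with coefficients in $[-1,1]$. It therefore extends to $CE(X)$.

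\begin{lem}\label{lem:Pi}
Let $c$ be a tensor \eqref{eq:lift} of degree $n$, and let $\eta\in\Omega_n$ be a $q$-form. Then $\Pi(c\otimes\eta)$ is a linear combination of chains $(c',0)$ and $(0,c')$, where $c'$ is a cyclic permutation of an iterated face of $c$, of degree $n'$ with $|n'-(n-q)|\le1$. Moreover:
\begin{itemize}
\item[(a)] the absolute values of the coefficients add up to at most $C(n+1)^C\sup\|\eta\|/q!$, where $C$ is an absolute constant;
\item[(b)] for each $c'$ that occurs, there is a point of the support of $\eta$ at which $t_i\ge1/(n+1)$ for all the vertices $x_i$ retained in $c'$.
\end{itemize}
\end{lem}
\begin{proof}
We have $\Pi=(1-hb)\sum_mP^*(-bh)^m$, and only $m=q$ and $m=q-1$ contribute. The term $m=q-1$ is, up to sign, $d\bar\theta$ times the corresponding term for $\iota\eta$, and $\|\iota\eta\|\le q\|\eta\|$. Applying $1-hb$ and rewriting the result by Lemma \ref{lem:W} costs a factor polynomial in $n$ and removes at most one more vertex. So it suffices to study $P^*(bh)^m(c\otimes\eta)$ for an $m$-form $\eta$. For $m=0$ this is evaluation at the barycenter, and both claims are clear.

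Let $m\ge1$ and expand each $b$. We obtain a sum over the flags of faces $E^{(0)}\subset\cdots\subset E^{(m)}=E_n$, where the simplex $E^{(j)}/\rr$ has $n_j=n+1-m+j$ vertices. There are $n_1\cdots n_m$ flags. The coefficient attached to a flag is $\pm\int_{[0,1]^m}\Psi^*\eta$, where
$$\Psi(u)=H^{(m)}_{u_m}\circ\cdots\circ H^{(1)}_{u_1}(\theta^0).$$
Here $H^{(j)}$ is the homotopy of $E^{(j)}$, and $\theta^0$ lies over the barycenter of $E^{(0)}/\rr$.

Let $p_j\in\Delta^n$ be the barycenter of the $j$-th face. The image of $\Psi(u)$ in $\Delta^n$ is the point $r_m$ defined by
$$r_0=p_0,\qquad r_j=u_jr_{j-1}+(1-u_j)p_j .$$
It is a convex combination of $p_0,\dots,p_m$, which proves (b).

Put $e_j=p_{j-1}-p_j$ and $v_j=r_{j-1}-p_j$, so that $v_1=e_1$ and $v_{j+1}=u_jv_j+e_{j+1}$. Lift tangent vectors of $\Delta^n$ to $E_n$ by keeping $\theta_0$ fixed. Then
$$\frac{\partial\Psi}{\partial u_j}=u_m\cdots u_{j+1}\,v_j+c_j\mathbf 1,\qquad\mathbf 1=(1,\dots,1).$$
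We have $|c_j|\le2m$, because $\Psi$ is affine in $u_j$ and its coordinates stay within $m$ of those of $\theta^0$. The recursion for the $v_j$ gives $v_1\wedge\cdots\wedge v_j=e_1\wedge\cdots\wedge e_j$ for all $j$, and
$$\bigwedge_{l\ne j}v_l=e_1\wedge\cdots\wedge e_{j-1}\wedge(u_je_j+e_{j+1})\wedge e_{j+2}\wedge\cdots\wedge e_m\qquad(j<m).$$

Each $n_je_j$ is a convex combination of differences of vertices of $\Delta^n$. In the coordinates $\theta_i$, such a difference is, up to sign, the indicator vector of an interval of indices, and so is $\mathbf 1$. A matrix whose columns are such vectors is totally unimodular. Hence the value of $\eta$ on any $m$ of the vectors $n_je_j$ and $\mathbf 1$ is at most $\|\eta\|$ in absolute value.

In the exterior product of the $\partial\Psi/\partial u_j$, the term without $\mathbf 1$ carries the factor $\prod u_j^{j-1}$. Each term containing $\mathbf 1$ carries $c_j$ times a factor at most $\prod_{l\ge2}u_l^{l-2}$. Integrating, we obtain
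$$\Big|\int\Psi^*\eta\Big|\le\frac{\sup\|\eta\|}{n_1\cdots n_m}\Big(\frac1{m!}+\frac{4m^2(n+1)}{(m-1)!}\Big).$$
Summing over the flags proves (a).
\end{proof}

\subsection{Chain maps}

A loop form $\eta$ over $X$ defines a map from the complex $\mathcal D$ of a point to that of $X$. For a homogeneous tensor $c$ of type $\sigma\in G^{n+1}$ and $\zeta\in\Omega_n$, it is given by
$$\eta\cdot(c\otimes\zeta)=(-1)^{n|\eta|}\sum_\xi c_\xi\otimes(\eta_{\xi,\sigma}\wedge\zeta).$$
The compatibility of $\eta$ with the faces and the cyclic permutation shows that this is well defined, and that $\partial(\eta\cdot x)=D\eta\cdot x+(-1)^{|\eta|}\eta\cdot\partial x$. For a finite chain $x\in\mathcal W$ put $L_\eta x=\Pi(\eta\cdot x)$. Then
\begin{equation}\label{eq:L}
\partial L_\eta-(-1)^{|\eta|}L_\eta\partial=L_{D\eta}.
\end{equation}
This construction is natural for $G$-maps $X\to X'$, where loop forms are pushed forward by summing over the fibers.

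\begin{defn}
A loop form $\eta$ over $X$ is \emph{$(\rho,\tau)$-tame} if there are a constant $C$ and a proper function $\psi:X\to[0,\infty)$ such that its components $\eta^{(q)}$ of degree $q$ satisfy
$$\sum_\xi\sup_{E_n}\|\eta^{(q)}_{\xi,\sigma}\|\le C(n+1)\,e^{\rho\ell(\sigma)}\,\tau^{-q}\,\half q!\,,$$
and such that $\sum_{i=0}^nt_i\,\psi(x_i^{-1}\xi)\le1$ on the support of $\eta_{\xi,\sigma}$.
\end{defn}

When $X$ is a point, the second condition holds with $\psi=0$.

\begin{prop}\label{prop:bounded}
For each graded compact disk $S\subset B^\rho$ there is a number $\tau\ge1$ with the following property. For every $X$ and every $(\rho,\tau)$-tame loop form $\eta$ over $X$, the operator $L_\eta$ extends to a bounded map $CE_S\to CE_{S'}$, for some compact disk $S'\subset B(X)$. Its image lies in the summand $CE(X)$.
\end{prop}
\begin{proof}
Let $M\ge1$ bound the norm $\|\cdot\|_\rho$ on $S$, and put $\tau=16M$. For $s\in S$ homogeneous of degree $g$, let $\tilde s=e^{\rho|g|}s$. These elements form a precompact subset of $B$, of norm at most $M$. Since $\psi$ is proper, the elements
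$$8M\,e^{-\psi(\xi)}(2M)^{-j}\,\delta_\xi\,\tilde s_1\cdots\tilde s_j\qquad(\xi\in X,\ j\ge1)$$
generate a compact disk $S'$ in $B(X)$.

Let $c=s_0\otimes\cdots\otimes s_n$, with homogeneous $s_i\in S$, be of type $\sigma$. Consider a tensor $c'$, of degree $n'$, produced by $\eta^{(q)}_{\xi,\sigma}$ in $L_\eta(c,0)$ or $L_\eta(0,c)$. Then $|n'-(n-q)|\le2$. It has one factor $\delta_{\xi_i}s_{i+1}\cdots s_{i+j}$ for each retained vertex $x_i$. By Lemma \ref{lem:Pi}(b) and tameness, the sum of the $\psi(\xi_i)$ over the retained vertices is at most $n+1$. Hence
$$\|c'\|_{S'}\le e^{-\rho\ell(\sigma)}(2eM)^{n+1}(8M)^{-n'-1}.$$

We also have $\half n!\le C(n+1)^C2^{n/2}\,\half{n'}!\,\half q!$ and $(\half q!)^2\le q!$. Combine these inequalities with Lemma \ref{lem:Pi}(a). The norm in $CE_{S'}$ of the contribution of $\eta^{(q)}$, multiplied by $\half n!$, is then at most
$$C(n+1)^C(2\sqrt2\,eM)^n(8M)^{q-n}\tau^{-q}\le C'2^{-q},$$
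because $2\sqrt2\,e<8$. The constants do not depend on $c$, $n$ or $q$. Summing over $q$ completes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
By Lemma \ref{lem:weights}, it suffices to show that a cycle $x$ of $CE(B^\rho)$, $\rho>0$, is a boundary in $CE(B)$. Choose graded compact disks $S_0\subset S$ in $B^\rho$ such that $x\in CE_{S_0}$, the map $\partial:CE_{S_0}\to CE_S$ is bounded, and $\partial x=0$ in $CE_S$. Let $\tau$ be given by Proposition \ref{prop:bounded} for $S$. By continuity, \eqref{eq:L} yields
\begin{equation}\label{eq:Lx}
\partial L_\eta x=L_{D\eta}x
\end{equation}
whenever $\eta$ and $D\eta$ are $(\rho,\tau)$-tame.

Apply Proposition \ref{prop:connection} with $\kappa=40\tau^2$ and with $\rho/3$ in place of $\rho$. Let $\chi$ be a smooth function equal to $1$ below $1/40$ and to $0$ above $1/20$. Where $\iota\beta>0$, the form $D\beta=\iota\beta+d\beta$ is invertible and $D(\beta\wedge(D\beta)^{-1})=1$. Define
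\begin{align*}
\Xi&=\big(1-\chi(\iota\beta)\big)\sum_{k\ge0}\frac{(-1)^k\,\beta\wedge(d\beta)^k}{(\iota\beta)^{k+1}},\\
\Theta&=1-D\Xi=\chi(\iota\beta)+\chi'(\iota\beta)\,d(\iota\beta)\wedge\beta\wedge(D\beta)^{-1}.
\end{align*}
Then $D\Theta=0$, and $\Theta$ is supported where $\iota\beta\le1/20$. By Proposition \ref{prop:connection}(a),
$$40^k(1+\|\beta\|)\,\|(d\beta)^k\|\le Ce^{\rho\ell/3}\tau^{-2k}k!,\qquad\|d(\iota\beta)\|=\|\iota\,d\beta\|\le Ce^{\rho\ell/3}.$$
Thus the components of degree $q$ of $\Xi$ and $\Theta$ have norm at most $Ce^{2\rho\ell/3}\tau^{-q}\half q!$, and both forms are tame. From \eqref{eq:PiW} and \eqref{eq:Lx} we obtain, in $CE(B)$,
\begin{equation}\label{eq:localized}
x=L_1x+\partial hx=L_\Theta x+\partial(L_\Xi x+hx).
\end{equation}

It remains to show that $L_\Theta x$ is a boundary. Let $X_p$ be the set of tuples $(Y_0,\dots,Y_p)$ of non-empty subsets of $G$ whose union has diameter at most $4R_0$. It has finite stabilizers and finitely many orbits, so $CE(X_p)$ is acyclic by Lemma \ref{lem:local}. Let $X_{-1}$ be a point. The alternating sums of the maps omitting one entry give chain maps $\check\delta:CE(X_p)\to CE(X_{p-1})$ with $\check\delta^2=0$.

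Near the support of $\Theta$, put $\chi_Y=\tilde\chi_Y/\sum_{Y'}\tilde\chi_{Y'}$. Define a loop form $\eta_p$ over $X_p$ by
$$(\eta_p)_{Y_0,\dots,Y_p}=\chi_{Y_0}\,d\chi_{Y_1}\wedge\cdots\wedge d\chi_{Y_p}\wedge\Theta .$$
By Proposition \ref{prop:connection}(c), this expression vanishes for tuples outside $X_p$. It also vanishes identically for large $p$, since only boundedly many $d\chi_Y$ are non-zero at a point of the support of $\Theta$. Parts (b) and (c) of that proposition show that $\eta_p$ and $D\eta_p$ are $(\rho,\tau)$-tame. The required proper function on $X_p$ is $\psi(d(1,Y_0))$, and the powers of $\ell$ coming from the $d\chi_Y$ are absorbed by $e^{\rho\ell/3}$.

The relations $\sum\chi_Y=1$, $\sum d\chi_Y=0$ and $\iota\,d\chi_Y=0$ give $\check\delta\eta_0=\Theta$ and $\check\delta\eta_{p+1}=D\eta_p$. By \eqref{eq:Lx}, the chains $y_p=L_{\eta_p}x\in CE(X_p)$ therefore satisfy
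$$\check\delta y_0=L_\Theta x,\qquad\check\delta y_{p+1}=\partial y_p,\qquad y_p=0\ \text{ for large }p .$$

We construct $z_p\in CE(X_p)$ with $y_p=\partial z_p+\check\delta z_{p+1}$ by descending induction, starting from $z_p=0$ for large $p$. If the equation holds for $p+1$, then $\partial y_p=\check\delta y_{p+1}=\partial\check\delta z_{p+1}$. So $y_p-\check\delta z_{p+1}$ is a cycle of the acyclic complex $CE(X_p)$, and $z_p$ exists. Finally $L_\Theta x=\check\delta y_0=\partial\check\delta z_0$.
\end{proof}

\begin{rmk}\label{rmk:bass}
Formula \eqref{eq:localized} does not use the hypothesis on finite subgroups. By Proposition \ref{prop:connection}(c), $\Theta_\sigma$ vanishes unless $g_\sigma$ preserves a non-empty set of diameter at most $4R_0$. Hence every class in $HL_*(\ell^1(G,A))$ has a representative supported on finitely many conjugacy classes of finite order. For $A=\cc$, applying this to the Chern character of an idempotent and taking the component of degree zero recovers the theorem of \cite{OAI2}.
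\end{rmk}

To pass from Theorem \ref{thm:vanishing} to Theorem \ref{thm:main}, we use two facts about the Kasparov category $KK^G$ of separable $G$-$C^*$-algebras.
\begin{itemize}
\item[(i)] Every homotopy invariant, split exact and stable functor factors through $KK^G$, and so does every natural transformation between such functors \cite{Mey00}. Here stability means that the corner embeddings $A\otimes\mathcal K(\mathcal H)\to A\otimes\mathcal K(\mathcal H\oplus\mathcal H')$ are inverted, for separable $G$-Hilbert spaces $\mathcal H\ne0$ and $\mathcal H'$.
\item[(ii)] There is an exact triangle $\mathsf P\to\cc\to\mathsf N\to\Sigma\mathsf P$ in $KK^G$ such that $\mathsf N\cong0$ in $KK^H$ for each finite subgroup $H$, and $\mathsf P$ lies in the localizing subcategory generated by the $C_0(G/H)$ with $H$ finite. The functor $\Ktop_*(G;-)$ is homological, commutes with countable direct sums, and vanishes on $\mathsf N\otimes A$ for all $A$ \cite{MN}.
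\end{itemize}

\begin{lem}\label{lem:functor}
The functor $\mathcal F(A)=HL_*(\ell^1(G,A))$ defines a homological functor on $KK^G$ which commutes with countable direct sums.
\end{lem}
\begin{proof}
By Theorem \ref{thm:HL}(a), $\mathcal F$ is homotopy invariant and has exact sequences for extensions with an equivariant bounded linear section. These include split extensions and the extensions attached to mapping cones.

If $U$ is the representation of $G$ on $\mathcal H$, the map $au_g\mapsto a(1\otimes U_g)u_g$ is an isometric isomorphism from $\ell^1(G,A\otimes\mathcal K(\mathcal H))$ to the same algebra formed with the trivial action on $\mathcal H$. It is compatible with corner embeddings. For the trivial action, stability follows from Theorem \ref{thm:HL}(b) and (c), applied to the subalgebras $M_j(\ell^1(G,A))$ and the compressions onto them. So (i) applies. The assertion on direct sums follows from Theorem \ref{thm:HL}(c), applied to the finite partial sums.
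\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (i), (ii) and Lemma \ref{lem:functor}, $\ch\circ\mu$ is a natural transformation between homological functors on $KK^G$ that commute with countable direct sums. The algebras for which it is invertible on all suspensions therefore form a localizing subcategory $\mathcal T$.

Let $H$ be finite and put $A'=C_0(G/H)\otimes A$. The finite subsets of $G/H$ cut out an increasing sequence of corners $M_j(A\rtimes H)$. Their union is dense in both $\ell^1(G,A')$ and $A'\rtimes_rG$. Hence the inclusion $\ell^1(G,A')\to A'\rtimes_rG$ is an isomorphism in $K$-theory. Since the Baum--Connes conjecture holds for the proper algebra $A'$, the map $\mu$ is an isomorphism for $A'$. By Theorem \ref{thm:HL}(b) and (c), the Chern character of $\ell^1(G,A')$ is identified with that of $A\rtimes H$, which is an isomorphism by Theorem \ref{thm:HL}(d). The same argument applies to suspensions. Thus $C_0(G/H)\otimes A\in\mathcal T$ for every finite $H$, and so $\mathsf P\otimes A\in\mathcal T$.

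For each finite $H$, the algebra $(\mathsf N\otimes A)\rtimes H$ is $KK$-contractible, so its local cyclic homology vanishes. Theorem \ref{thm:vanishing} gives $\mathcal F(\mathsf N\otimes A)=0$, and likewise for suspensions. As $\Ktop_*(G;\mathsf N\otimes A)=0$ too, we have $\mathsf N\otimes A\in\mathcal T$. The triangle in (ii), tensored with $A$, now shows that $A\in\mathcal T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For (a), take $A=\cc$ and use the identification of $\Ktop_i(G)\otimes\cc$ with $\bigoplus_{(g)}\bigoplus_kH_{i+2k}(Z_g,\cc)$ \cite{BC,Luck}.

For (b), the algebra $A_\alpha$ is of type I, so Theorem \ref{thm:main} applies. If the action is proper, then $\Ktop_*(G;A_\alpha)\cong K_*(A_\alpha\rtimes_rG)$. If $Z$ is a cocompact manifold model of $\underline EG$, then Kasparov's Poincar\'e duality \cite{EmM} gives
$$\Ktop_*(G;A_\alpha)=KK^G_*(C_0(Z),A_\alpha)\cong K_*\big((C_0(T^*Z)\otimes A_\alpha)\rtimes_rG\big).$$
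These are the twisted $K$-groups of the orbifolds $[M/G]$ and $[(T^*Z\times M)/G]$ respectively. The theorem \eqref{eq:TX} of Tu and Xu completes the proof.
\end{proof}

\end{document}
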